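\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsl}{\lessapprox}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{Growth of Velocities in Self-Gravitating, Collisionless Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Collisionless matter moving under its own gravity is described by the attractive Vlasov-Poisson system.
For every compactly supported $C^1$ initial distribution, with no assumption of smallness or symmetry, we prove that the largest particle speed grows at most like $t^{1/16+\eps}$.
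The main difficulty is that fast particles may form bound clusters, whose internal forces never decay.
We remove these forces by means of a collective velocity, obtained from a convex envelope of the velocity distribution.
The remaining forces are controlled by crossing estimates for pairs of particles, compensated integrability, and a pointwise bound of the density by the potential.
\end{abstract}

\maketitle

\section{Introduction}
Let $f(t,x,v)\ge0$ be the phase space density of a large collection of stars at time $t\geq 0$, position $x\in\R^3$ and velocity $v\in\R^3$. If collisions are neglected, $f$ solves the gravitational Vlasov-Poisson system
\begin{equation}
\tag{VP}\label{VP}
\left\{\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
&\rho(t,x)=\int f(t,x,v)\,dv,\qquad U(t,x)=\int\frac{\rho(t,x')}{|x-x'|}\,dx',\qquad E=\nabla_xU,
\end{aligned}\right.
\end{equation}
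with $f(0)=f_0$. Every nonnegative $f_0\in C^1_c(\R^6)$ launches a unique global classical solution \cite{LP,Pf,Sch91}. The mass, the norm $\|f(t)\|_\infty$ and the total energy are conserved. Although the potential energy is negative, a standard interpolation (see \cite{Rein}) gives
\begin{equation}\label{kin}
\sup_{t\ge0}\iint|v|^2f(t,x,v)\,dv\,dx<\infty .
\end{equation}
The global theory is governed by the maximal speed
$$P(t)=\sup\{|v|:(x,v)\in\supp f(s),\ 0\le s\le t\},$$
and it is an old question how fast this quantity can grow.

For spherically symmetric data \cite{Batt} and for small data \cite{BD}, $P$ is bounded. For general data, Horst \cite{Horst} proved a bound that is linear up to a logarithm. Sublinear bounds covering the attractive case were found by Schaeffer \cite{Sch11} and Pallard \cite{Pal}, with exponents $11/15$ and $2/3$, again up to logarithms. Much more is known when the force is repulsive. There, a series of works lowered the exponent from $2/3$ \cite{Rein98} to $2/15$ \cite{CL} and $2/21$ \cite{Wang1}, and Wang \cite{Wang2} recently proved that $P$ is bounded. All of these repulsive results rest on the dispersive estimate $\iint|v-x/t|^2f\le C/t$ of \cite{IR,Per}. That estimate is false for \eqref{VP}, which has steady states, and we know of no comparable bound on $P$ in the literature on the attractive case. The purpose of this paper is to obtain one without using any decay of the solution.

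\subsection{Overview and Organization}
We fix $0\le f_0\in C_c^1(\R^6)$ with $f_0\not\equiv0$, and $\eps\in(0,\frac1{100}]$. In Sections \ref{prelim}--\ref{inter} and in Lemma \ref{tail}, $T$ and $P$ are numbers, with $P$ sufficiently large, such that
\begin{equation}
\tag{A}\label{A}
|v|\le P\ \text{ on }\supp f(t)\ \text{ for }0\le t\le T,\qquad T\le P^{16-7\eps}.
\end{equation}
All times lie in $[0,T]$. We write $a\lesssim b$ for $a\le Cb$, and $a\lsl b$ for $a\le C(\log P)^Cb$. The constant $C$ may depend on $f_0$ and $\eps$, but not on $T$ or $P$. By \eqref{A}, we have $\rho\lesssim P^3$, and $|x|\lesssim1+Pt\lesssim P^{17}$ on the support of $f(t)$.

We put $z=(x,v)$, $f'=f(t,z')$ and $f''=f(t,z'')$, and omit the differentials of these variables. The symbol $D_t$ denotes the derivative along characteristics, taken in both variables for a function of $(z,z')$. Finally, $\sigma$ is a fixed smooth, odd, nondecreasing function with $\sigma'\ge1$ on $[-1,1]$ and $\sigma'=0$ outside $[-2,2]$.

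Section \ref{prelim} contains general estimates for the density and for pairs of particles. The collective velocity is constructed in Section \ref{coll} and used in Section \ref{inter}. The theorem is proved in Section \ref{final}.

\subsection{Main Result}
\begin{theorem}\label{T1}
Let $0\le f_0\in C^1_c(\R^6)$ and let $f$ be the corresponding solution of \eqref{VP}. For every $\beta>\frac1{16}$ there is $C=C(f_0,\beta)$ such that
$$P(t)\le C(1+t)^\beta\qquad\text{for all }t\ge0.$$
\end{theorem}

\begin{remark}
We do not prove that $P$ is bounded, and we do not expect the exponent $1/16$ to be optimal. Whether $P$ is bounded for every solution of \eqref{VP} remains open.
\end{remark}

\subsection{Strategy of the Proof}
Fix a component $u$ of the velocity. By \eqref{kin}, the particles with $u\ge P/10$ have mass $O(P^{-2})$. We show that under \eqref{A} this mass drops by a factor $P^{-\eps}$ each time the level is raised by a small multiple of $P$. After finitely many steps it is negligible. A particle of speed comparable to $P$ then overtakes essentially all of the matter and can hardly be accelerated.

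The obstacle is that the fast particles may contain bound clusters. Inside a cluster, the time integral of $|E|$ grows linearly, although the cluster as a whole is not accelerated. We therefore replace $u$ by a collective velocity $\xi=\Theta(t,u)$, where $\Theta$ is constant on the intervals on which the distribution of $u$ is concentrated. Forces between particles in the same interval cancel in the evolution of $\xi$. Only pairs separated by a thin level, near which there is little mass, remain. Their interaction is bounded by the variation of $\xi$, with a small coefficient, plus a term coming from very small clusters. Iteration closes the estimate.

Several ingredients have antecedents. The envelope defining $\Theta$ is the one used in isotonic regression and for sticky particles \cite{BG}, and it plays a role similar to that of Graf's vector field \cite{Graf}. Crossing estimates go back to \cite{Pf,Sch91}, and the form used here is close to the passage lemma of \cite{Wang2}. Serre's inequality \cite{Se18,Se19} was applied to velocity-weighted densities in \cite{Wang2,Wu}. Lemma \ref{dens} combines the maximal function method of \cite{CDL} with the observation that backward characteristics must end in the initial support, which is used in \cite{BD} and \cite[Lemma 2.2]{Pank}.

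\section{Preliminaries}\label{prelim}

\subsection{A Pointwise Bound on the Density}
\begin{lemma}\label{dens}
We have $\rho\lsl PU$. Consequently, for every $r>0$,
\begin{equation}\label{ball}
\int_{|x'-x|\le r}\rho(t,x')\,dx'\lsl Pr^3\int\frac{\rho(t,x')}{r+|x-x'|}\,dx',\qquad\text{and}\qquad |E|\lsl P^{1/2}U.
\end{equation}
\end{lemma}

\begin{proof}
On the support of $\rho$ we have $U\gtrsim(1+Pt)^{-1}$ for $t\geq 1$, while $U\gtrsim1\gtrsim\rho$ for $t\le1$. So let $t\ge1$, let $x\in\supp\rho(t)$, and put $S=\{v:f(t,x,v)>0\}$. For $v\in S$, let $X_s(v)$ be the position at time $t-s$ of the characteristic through $(t,x,v)$. It lies in the closed ball $B_s=B(x,Ps)$.

Split $E(t-s)=E_1+E_2$, where $E_1$ is generated by $\rho(t-s)$ times a smooth cutoff that equals $1$ on $2B_s$ and is supported in $3B_s$. Let $M$ be the Hardy-Littlewood maximal operator and set $G_s=CM(|\nabla E_1|)+\operatorname{Lip}(E_2;B_s)$. The standard pointwise inequality for Sobolev functions gives
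$$|E(t-s,x')-E(t-s,x'')|\le|x'-x''|\,\big(G_s(x')+G_s(x'')\big)\qquad\text{for }x',x''\in B_s.$$
Choose $p$ with $1-1/p=1/\log P$. The maximal and Calder\'on-Zygmund operators have $L^p$ norms $O(\log P)$; see \cite{Stein}. Let $m_s$ be the mass in $3B_s$ at time $t-s$. By the inequalities of H\"older and Young,
$$\int_{B_s}M(|\nabla E_1|)\lsl m_s^{1/p}\big(|B_s|\,\|\rho\|_\infty\big)^{1-1/p}\lesssim m_s+P^{-100}|B_s|\,\|\rho\|_\infty .$$
We estimate $\nabla E_2$ directly from the kernel. Since no particle moves farther than $Ps$ in time $s$, we obtain
\begin{equation}\label{Gs}
\int_{B_s}G_s\lsl\int\Big(1+\frac{|x'-x|}{Ps}\Big)^{-3}\rho(t,x')\,dx'+P^{-94}s^3 .
\end{equation}

Let $S_s$ be the set of $v\in S$ such that $\int_0^s\tau G_\tau(X_\tau(v))\,d\tau\le\frac18$. For $v,v'\in S_s$, put $\Delta(\tau)=X_\tau(v)-X_\tau(v')$ and $\kappa=\sup_{0<\tau\le s}|\Delta(\tau)|/\tau$. Then $\Delta(0)=0$, $\Delta'(0)=v'-v$, and $|\Delta'(\tau)-\Delta'(0)|\le\kappa/4$. It follows that $\kappa\le\frac43|v-v'|$ and
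$$|X_s(v)-X_s(v')|\ge\tfrac23s|v-v'|.$$
Thus $X_s$ has a Lipschitz inverse on $X_s(S_s)$, with constant $3/(2s)$. As $X_t(S)$ lies in the initial spatial support, $|S_t|\lesssim t^{-3}\lesssim PU(t,x)$. For the remaining velocities, \eqref{Gs} yields
$$\tfrac18|S\setminus S_t|\le\int_0^ts\int_{S_s}G_s(X_s(v))\,dv\,ds\lesssim\int_0^ts^{-2}\int_{B_s}G_s\,ds\lsl PU(t,x)+P^{-62}.$$
Here we used $\int_0^\infty s^{-2}(1+R/(Ps))^{-3}ds=P/(2R)$. Since $U\gtrsim P^{-17}$ and $\rho\le\|f_0\|_\infty|S|$, the first claim follows.

Integrating it over a ball gives the first estimate in \eqref{ball}. The second follows by using the first for dyadic $r\le P^{-1/2}$ and bounding the rest of the field by $P^{1/2}U$.
\end{proof}

\subsection{Estimates for Pairs of Particles}
For a time-dependent set $\cR=\cR(t)$ of pairs $(z,z')$, define
$$Q[\cR]=\int_0^T\!\!\iint_{\cR}\frac{ff'}{|x-x'|^2}\,dt,\qquad N_r[\cR]=\int_0^T\!\!\iint_{\cR\cap\{|x-x'|\le r\}}ff'\,dt,$$
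$$Y[\cR]=\sup_{r>0}r^{-1}N_r[\cR],\qquad D[\cR]=\sup_{r>0}r^{-3}N_r[\cR].$$
For a unit vector $e$, define $Y_e[\cR]\ge Y[\cR]$ in the same way as $Y[\cR]$, with the condition $|(x-x')\cdot e|\le r$. A dyadic decomposition gives $Q\lesssim r_0D+r_0^{-1}Y$ for every $r_0>0$. Hence
\begin{equation}\label{QYD}
Q[\cR]\lesssim\big(Y[\cR]\,D[\cR]\big)^{1/2}.
\end{equation}
The next three lemmas bound the two factors.

\begin{lemma}\label{cross}
Let $\eta(t,z,z')$ be Lipschitz and vanish on $\{0\}\times\supp f_0\times\supp f_0$. Suppose that $\eta\,(v-v')\cdot e$ is nonnegative everywhere and at least $w>0$ on $\cR$. Then
$$Y_e[\cR]\lesssim w^{-1}\int_0^T\!\!\iint|D_t\eta|\,ff'\,dt.$$
\end{lemma}

\begin{proof}
Differentiate $\iint\sigma((x-x')\cdot e/r)\,\eta ff'$ in time. The term in which $\sigma$ is differentiated is at least $w/r$ times the mass of the pairs in $\cR$ with $|(x-x')\cdot e|\le r$. The other term and the value at time $T$ are both controlled by $\int_0^T\!\iint|D_t\eta|ff'$.
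\end{proof}

\begin{lemma}\label{three}
Let $\cR\subset\cR^*$ be symmetric sets of pairs. Suppose that for every $(z,z')\in\cR(t)$ and every $z''$, at least one of $(z,z'')$ and $(z',z'')$ belongs to $\cR^*(t)$. Then
$$Q[\cR]\lsl P^{1/2}\big(Y[\cR^*]+P^{-200}\big).$$
\end{lemma}

\begin{proof}
Let $U_*(z)$ be the integral of $f''/|x-x''|$ over those $z''$ with $(z,z'')\in\cR^*$. If $(z,z')\in\cR$ and $|x-x'|\le r$, then
$$\int\frac{f''}{r+|x-x''|}\le U_*(z)+U_*(z').$$
By symmetry, at the cost of a factor $2$, we may restrict $N_r[\cR]$ to pairs with $U_*(z')\le U_*(z)$. For such pairs, \eqref{ball} shows that the mass in $B(x,r)$ is $\lsl Pr^3U_*(z)$. Integrating first in $z'$, we find
$$D[\cR]\lsl P\int_0^T\!\!\iint_{\cR^*}\frac{ff'}{|x-x'|}\,dt\lsl P\big(Y[\cR^*]+P^{-200}\big).$$
In the last step we summed over dyadic distances between $P^{-200}$ and $CP^{17}$, and used $\rho\lesssim P^3$ at smaller distances. Now apply \eqref{QYD}.
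\end{proof}

The last lemma relies on the following result.

\begin{theorem*}[Serre \cite{Se18,Se19}]
Let $\mathbf A$ be an integrable, compactly supported field of symmetric, positive semidefinite matrices on $\R^4$, whose row-wise divergence is a finite measure. Then $\int(\det\mathbf A)^{1/3}\le C\|\operatorname{Div}\mathbf A\|^{4/3}$, where $\|\cdot\|$ is the total variation.
\end{theorem*}

\begin{lemma}\label{serre}
Let $0\le\chi(t,z)\le1$ be Lipschitz, supported in $|v-v_0|\le3w$, and zero on $\{0\}\times\supp f_0$. Put $\rho_\chi=\int\chi f\,dv$ and assume that $\int\rho_\chi\,dx\le\mu$ at all times. Then
$$\int_0^T\!\!\int\rho_\chi^2\,dx\,dt\lesssim\mu^{1/3}V,\qquad\text{where}\quad V=\int_0^T\!\!\int\big(w|D_t\chi|+\chi|E|\big)f\,dt.$$
\end{lemma}

\begin{proof}
Let $I\subset[0,T]$ be an interval and let $V_I$ be its contribution to $V$. Define
$$g(s,x,p)=w^3(\chi f)(s/w,\,x+v_0s/w,\,v_0+wp)\quad\text{for }s/w\in I,$$
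extend $g$ by zero, and set $\mathbf A=\int(1,p)\otimes(1,p)\,g\,dp$. Since $|p|\le3$ on the support of $g$, the Vlasov equation gives $\|\operatorname{Div}\mathbf A\|\lesssim\sup_I\int\rho_\chi+V_I/w$.

We have $\det\mathbf A=\rho_\chi^4\det\Sigma$, where $\Sigma$ is the covariance matrix of $p$. Half of the mass of $g(s,x,\cdot)$ lies in an ellipsoid of volume $C(\det\Sigma)^{1/2}$, and $g\lesssim w^3$. Hence $(\det\mathbf A)^{1/3}\gtrsim w^{-2}\rho_\chi^2$, and Serre's theorem yields
$$\int_I\int\rho_\chi^2\,dx\,dt\lesssim w\Big(\sup_I\int\rho_\chi\,dx+V_I/w\Big)^{4/3}.$$
If $V\le w\mu$, take $I=[0,T]$ and note that $\int\rho_\chi\le V/w$. Otherwise, divide $[0,T]$ into at most $2V/(w\mu)$ intervals with $V_I\le w\mu$ and add the estimates.
\end{proof}

\section{The Collective Velocity}\label{coll}
Let $e$ be one of the vectors $\pm e_i$, and write $u=v\cdot e$ and $y=x\cdot e$. By \eqref{kin}, there is $C_0\ge1$ such that $\int_{u>P/10}f\le C_0P^{-2}$. Fix $\delta=(10\lceil100/\eps\rceil)^{-1}$. In this section and the next we assume that
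\begin{equation}
\tag{B}\label{B}
c_*\ge\frac P{10},\qquad P^{-100}\le m\le C_0P^{-2},\qquad\int_{u>c_*}f(t)\le m\quad\text{for }0\le t\le T.
\end{equation}
Since $P$ is large, $f_0$ vanishes for $u\ge c_*$.

Let $n=n(\eps)$ be a large integer, to be fixed in Section \ref{final}. For $0\le j\le n$, set
$$d=\frac{\delta P}{10n+1},\qquad\ell_j=c_*+\delta P-10jd,\qquad\lambda_j=2000\cdot10^{5j}\,\frac{C_0P^{-2}}{d}.$$
Thus $d\sim P$, $\lambda_j\sim P^{-3}$ and $\ell_j\ge c_*+d$. We also use three velocity scales,
$$h_0\sim P^{-6+3\eps},\qquad h_1\sim P^{-5/2+\eps},\qquad h_2=d/100,$$
where $h_0$ and $h_1$ are chosen of the form $2^{-i}h_2$.

Let $\nu=\nu_t$ be the distribution of $u$ under $f(t)$, restricted to $(c_*,\infty)$. It has a bounded density and mass at most $m$. The set of \emph{thin levels} is
$$\cT_j(t)=\big\{c\ge\ell_j:\ \nu_t([c-h,c+h])\le\lambda_jh\ \text{ for all }h>0\big\}.$$
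Let $\cS_j(t)$ be the set of pairs for which the closed interval between $u$ and $u'$ meets $\cT_j(t)$. The two main quantities are
$$Z_j=Q[\cS_j],\qquad W_j=\int_0^T\!\!\iint_{\cS_j}\frac{|u-u'|+h_1}{|x-x'|^2}\,ff'\,dt.$$
Both are nondecreasing in $j$, and $h_1Z_j\le W_j$.

Now fix $j<n$ and a parameter $\alpha\in[\lambda_{j+1}/8,\lambda_{j+1}/4]$. Define
$$\Psi(t,c)=\int(u-c)_+\,d\nu_t(u),\qquad g(t,c)=\frac{c^2}2-\frac{\Psi(t,c)}\alpha .$$
Let $\bar g(t,\cdot)$ be the convex envelope of $g(t,\cdot)$ and let $K=\{c:\bar g=g\}$ be the contact set. The components of $\R\setminus K$ are bounded intervals, which we call \emph{gaps}. For a function $F$ of $c$, we denote by $\widehat F$ the function that equals $F$ on $K$ and interpolates it linearly on each gap. In particular, $\bar g=\widehat g$. The \emph{collective velocity} is
$$\xi=\Theta(t,u),\qquad\Theta=\partial_c\bar g .$$

\begin{lemma}\label{env}
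At each time the following hold.
\begin{enumerate}
\item The function $\Theta$ is nondecreasing, $1$-Lipschitz and constant on each gap, and $|\Theta(c)-c|\le d/1000$.
\item Every gap $I$ satisfies $\nu(I)=\alpha|I|$, so that $|I|\le d/2000$. On $K$ the density of $\nu$ is at most $\alpha$ almost everywhere.
\item $K\cap[\ell_{j+1},\infty)\subset\cT_{j+1}$.
\item If $c\in\cT_j$, then $|\Theta(c+s)-\Theta(c)-s|\le10^{-3}|s|$ for all $s\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $K$ we have $\Theta=\partial_cg=c+\alpha^{-1}\nu((c,\infty))$. Hence, for $c<c'$ in $K$,
$$0\le\Theta(c')-\Theta(c)=c'-c-\alpha^{-1}\nu((c,c')),$$
and the left inequality is an equality when $(c,c')$ is a gap. Since $m/\alpha\le d/2000$, this proves (1) and (2).

If $c\in K$, then $g(c+2h)+g(c-2h)\ge2g(c)$. This implies $h\,\nu([c-h,c+h])\le4\alpha h^2$, which gives (3).

Finally, let $c\in\cT_j$ and $\vartheta=\lambda_j/\alpha\le8\cdot10^{-5}$. Then
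$$(1-\vartheta)\frac{s^2}2\le g(c+s)-g(c)-s\,\partial_cg(c)\le\frac{s^2}2 .$$
The lower bound is convex, so $c\in K$ and $\bar g$ obeys the same bounds. By (1), the function $b(s)=s-\Theta(c+s)+\Theta(c)$ is nondecreasing, and $b(0)=0$. For $s>0$ we conclude that $s\,b(s)\le\int_0^{2s}b\le2\vartheta s^2$. The case $s<0$ is the same.
\end{proof}

Next we compute the evolution of $\xi$. Define
$$F(t,c)=\int_{u>c}E\cdot e\,f,\qquad\Phi(t,c)=\iint_{u'<c<u}\frac{ff'}{|x-x'|^2}.$$
The force kernel is odd, and therefore $|F|\le\Phi$.

\begin{lemma}\label{TV}
The function $\Theta$ is locally Lipschitz in $(t,c)$, and $\partial_t\Theta=-\alpha^{-1}\partial_c\widehat F$ almost everywhere in $c\ge c_*+d$. Moreover,
$$\int_0^T\!\!\int_{u\ge\ell_j-7d}|D_t\xi|\,f\,dt\lesssim Z_{j+1}.$$
\end{lemma}

\begin{proof}
The function $\partial_tg$ is continuous, and Lipschitz in $c$ uniformly on $[0,T]$. It equals $-F/\alpha$ for $c\ge c_*$. Since the gaps remain in a bounded set, $\bar g$ is locally Lipschitz in $t$.

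Fix $(t,c)$. For every $t'$, the value $\bar g(t',c)$ is at most the interpolant of $g(t',\cdot)$ formed with the contact set of time $t$, and equality holds at $t'=t$. Thus $\partial_t\bar g=\widehat{\partial_tg}$ wherever the derivative exists. Interpolation does not increase the Lipschitz constant in $c$, so the first claims follow.

We now have $D_t\xi=-\alpha^{-1}\partial_c\widehat F(u)+\partial_c\Theta(u)\,E\cdot e$. Almost everywhere on $K$ we have $\partial_c\widehat F=\partial_cF$, and $|\partial_cF|\,dc$ is dominated by the distribution of $u$ under $|E|f$. By Lemma \ref{env}(1) and (2),
$$\int_{u\ge\ell_j-7d}|D_t\xi|f\le2\int_{u\in K,\ u\ge\ell_j-7d}|E|f+\sum_I\Big|\int_{u\in I}E\cdot e\,f\Big|,$$
where the sum runs over the gaps that meet $[\ell_j-7d,\infty)$. In each term of the sum, the forces between two particles of $I$ cancel. In every pair that remains on the right side, a point of $K\cap[\ell_{j+1},\infty)$ lies between $u$ and $u'$. Such pairs belong to $\cS_{j+1}$ by Lemma \ref{env}(3).
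\end{proof}

We also need a convex function of $u$ whose evolution is controlled by $W_{j+1}$ rather than $Z_{j+1}$. Let $a$ be smooth and nondecreasing, with $a=0$ on $(-\infty,\ell_j-2d]$, $a=1$ on $[\ell_j-\frac32d,\infty)$, $|a'|\lesssim P^{-1}$ and $|a''|\lesssim P^{-2}$. Set
$$H(t,c)=\int_{-\infty}^ca(\Theta(t,b))\,db .$$
On the support of $f$ we have $0\le H(t,u)\lesssim P$. In addition, $H=0$ for $u\le\ell_j-2.001d$, and $H\ge d/3$ for $u\ge\ell_j-d$.

\begin{lemma}\label{H}
There is $\alpha\in[\lambda_{j+1}/8,\lambda_{j+1}/4]$ such that
\begin{equation}\label{Hest}
\int_0^T\bigg(\int|\partial_tH(t,u)|\,f+\iint\frac{|a(\xi)-a(\xi')|}{|x-x'|^2}\,ff'\bigg)dt\lesssim P^{-1}W_{j+1}.
\end{equation}
Consequently,
\begin{equation}\label{mass}
\sup_{0\le t\le T}\int_{u\ge\ell_j-d}f(t)\lesssim P^{-2}W_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
If $a(\xi)\ne a(\xi')$, then a point of $K\cap[\ell_j-3d,\infty)$ lies between $u$ and $u'$. Also, $|a(\xi)-a(\xi')|\lesssim|u-u'|/P$. This bounds the second term of \eqref{Hest} for every $\alpha$.

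For the first term, Lemma \ref{TV} and an integration by parts give
$$\partial_tH(t,c)=-\frac1\alpha\Big(a'(\Theta(c))\widehat F(c)-\int_{-\infty}^ca''(\Theta)\,\partial_b\Theta\,\widehat F\,db\Big).$$
Define the measure
$$\tau_\alpha=\mathbf 1_K\,dc+\sum_{\text{gaps }(c_-,c_+)}\frac{c_+-c_-}2\,(\delta_{c_-}+\delta_{c_+}).$$
Lemma \ref{env}(2), the bound $m/\alpha\lesssim P$, and the fact that $\partial_b\Theta$ vanishes off $K$ yield
\begin{equation}\label{Htau}
\int|\partial_tH|f\lesssim P^{-1}\int_{c\ge\ell_j-3d}\Phi\,d\tau_\alpha .
\end{equation}

We average this in $\alpha$. Let $q(c)=c^2/2$ and let $\Gamma_\alpha=\alpha\bar g$ be the convex envelope of $\alpha q-\Psi$. The argument used for $\partial_t\bar g$ shows that $\partial_\alpha\Gamma_\alpha=\widehat q$ almost everywhere, and a direct computation gives $\partial_c^2\widehat q=\tau_\alpha$. With $\alpha_0=\lambda_{j+1}/8$ we obtain, as measures in $c$,
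$$\int_{\alpha_0}^{2\alpha_0}\tau_\alpha\,d\alpha=\partial_c^2\Gamma_{2\alpha_0}-\partial_c^2\Gamma_{\alpha_0}\le2\alpha_0\,\mathbf 1_{K_*}\,dc,$$
where $K_*$ is the contact set for $\alpha=2\alpha_0$. By Lemma \ref{env}(3),
$$\int_0^T\!\!\int_{K_*\cap[\ell_j-3d,\infty)}\Phi\,dc\,dt\le W_{j+1}.$$
Hence the time integral of \eqref{Htau} is $\lesssim P^{-1}W_{j+1}$ for some $\alpha$, which proves \eqref{Hest}.

Finally, $\int Hf$ vanishes at $t=0$, and its derivative is $\int(\partial_tH+a(\xi)E\cdot e)f$. Symmetrizing the force term and using \eqref{Hest} gives \eqref{mass}.
\end{proof}

From now on, for each $j$ we fix $\alpha$ as in Lemma \ref{H}.

\section{Interaction Across Thin Levels}\label{inter}

\subsection{Nearby Velocities}
For $h_0\le h\le h_2$, let $\cW_j(h)$ be the set of pairs such that $u$ and $u'$ both lie within $20h$ of a common point of $\cT_j$. Let $\cW_j^>(h)$ be the subset on which $|u-u'|>h$. Put
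$$B_j(h)=Q[\cW_j(h)],\qquad A_j(h)=Q\big[\{(z,z'):\dist(u,\cT_j)\le h\}\big].$$
If $\dist(u,\cT_j)\le h<|u-u'|$, then Lemma \ref{env}(4) shows that $\Theta$ is not constant on the interval of length $h$ that starts at $u$ and points towards $u'$. This interval therefore meets $K$, and $(z,z')\in\cS_{j+1}$. Hence
\begin{equation}\label{AB}
A_j(h)\le B_j(h)+Z_{j+1}.
\end{equation}

\begin{lemma}\label{window}
Let $j<n$, $h_0\le h\le h_2$, $w>0$ and $\mu=26\lambda_jh$. Write $Z=Z_{j+1}$ and $A=A_{j+1}(h)$. Then
\begin{align}
Y[\cW_j^>(h)]&\lesssim\mu h^{-2}Z,\label{w1}\\
Y[\cW_j(h)\cap\{|v-v'|>w/2\}]&\lesssim\mu w^{-1}\big(Z/h+A/w\big),\label{w2}\\
D[\cW_j(h)\cap\{|v-v'|\le w\}]&\lesssim\mu^{1/3}w\big(Z/h+A/w\big).\label{w3}
\end{align}
\end{lemma}

\begin{proof}
Choose smooth cutoffs with values in $[0,1]$ as follows. The function $\gamma$ equals $1$ on $[-22,22]$ and is supported in $[-23,23]$. The function $\tilde\gamma$ equals $1$ on $[-23,23]$ and is supported in $[-24,24]$. The function $\varphi$ equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For integers $i$ with $ih\ge\ell_j-d$, define
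$$\gamma_i=\gamma(\xi/h-i),\qquad m_i(t)=\int\tilde\gamma(\xi/h-i)f,\qquad\varphi_i(t)=\varphi(m_i(t)/\mu).$$
These weights have three properties.

First, for each pair in $\cW_j(h)$ there is $i$ with $\varphi_i=\gamma_i(z)=\gamma_i(z')=1$. Indeed, let $c$ be the thin level and take $|ih-\Theta(c)|\le h$. By Lemma \ref{env}(4), both $\xi$ and $\xi'$ lie within $22h$ of $ih$. Moreover, $m_i\le\nu([c-26h,c+26h])\le\mu$.

Second, $\int\gamma_if\le2\mu$ whenever $m_i\le2\mu$, and Lemma \ref{TV} gives
\begin{equation}\label{var}
\sum_i\int_0^T\Big(|m_i'|+\int\big(|D_t\gamma_i|+\gamma_i|D_t\xi|/h\big)f\Big)dt\lesssim Z/h .
\end{equation}

Third, suppose that $\varphi_i\gamma_i\ne0$ and that $u$ lies in a gap. The whole gap then contributes to $m_i$, so its length is at most $2\mu/\alpha\le h$. Thus $\dist(u,\cT_{j+1})\le h$ wherever $\varphi_i\gamma_i\neq0$, and
\begin{equation}\label{abs}
\sum_i\int_0^T\!\!\int\varphi_i\gamma_i|E|f\,dt\lesssim A .
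\end{equation}

To prove \eqref{w1}, apply Lemma \ref{cross} with
$$\eta=\sum_i\varphi_i\gamma_i(z)\gamma_i(z')\,\sigma\big((\xi-\xi')/h\big).$$
Since $\Theta$ is monotone, $\eta\,(u-u')\ge0$. On $\cW_j^>(h)$, Lemma \ref{env}(4) gives $|\xi-\xi'|\ge h/2$, so that $\eta\,(u-u')\gtrsim h$. By \eqref{var}, $\int_0^T\!\iint|D_t\eta|ff'\lesssim\mu Z/h$.

For \eqref{w2}, some Cartesian component of $v-v'$ exceeds $w/4$ in absolute value. Apply Lemma \ref{cross} in each of the three directions, replacing $(\xi-\xi')/h$ by that component divided by $w$. By \eqref{var} and \eqref{abs}, $\int_0^T\!\iint|D_t\eta|ff'\lesssim\mu(Z/h+A/w)$.

For \eqref{w3}, let $\zeta$ be a cutoff that equals $1$ on $B(0,2)$ and is supported in $B(0,3)$. Consider the weights $\chi=\varphi_i\gamma_i\,\zeta((v-v_0)/w)$ with $v_0\in w\mathbb Z^3$. For each pair in question, one of these weights equals $1$ at both particles. Young's convolution inequality therefore gives $N_r\lesssim r^3\sum_\chi\int_0^T\!\int\rho_\chi^2$. Now apply Lemma \ref{serre}. By \eqref{var} and \eqref{abs}, the quantities $V$ sum to at most $C(wZ/h+A)$.
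\end{proof}

We combine these estimates through \eqref{QYD}. Let $k=\lceil300/\eps\rceil+2$.

\begin{lemma}\label{near}
If $j+k\le n$ and $h_0\le h\le h_2$, then
\begin{equation}\label{n1}
B_j(h)\lsl P^{-\eps}Z_{j+k}+m+P^{2\eps}Tm\,(P^{-3}h)^{5/3}.
\end{equation}
If $j+k+1\le n$, then also
\begin{equation}\label{n2}
Q[\cW^>_j(h)]\lsl P^{-\eps/2}Z_{j+k+1}+m+P^{3\eps}Tm\,P^{-9}h .
\end{equation}
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{window} and put
$$\theta=\mu^{2/3}/h\sim P^{-2}h^{-1/3}\lesssim P^{-\eps}.$$
By \eqref{QYD}, \eqref{w2} and \eqref{w3},
\begin{equation}\label{shell}
Q[\cW_j(h)\cap\{w/2<|v-v'|\le w\}]\lesssim\theta Z+\mu^{2/3}A/w .
\end{equation}
Let $w_*=P^\eps\mu^{2/3}$. Summing \eqref{shell} over dyadic scales, we see that the pairs with $|v-v'|>w_*$ contribute $\lsl P^{-\eps}(Z+A)$.

For fixed $z$, the partners $z'$ with $|v-v'|\le w_*$ have spatial density $\lesssim w_*^3$ and total mass $\lesssim\mu$. The integral of $f'/|x-x'|^2$ over them is thus $\lesssim\mu^{1/3}w_*^2=P^{2\eps}\mu^{5/3}$. The relevant particles $z$ have mass at most $m$. Using \eqref{AB}, we arrive at
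$$B_j(h)\lsl P^{-\eps}\big(Z_{j+2}+B_{j+1}(h)\big)+P^{2\eps}Tm\,(P^{-3}h)^{5/3}.$$
Iterate this $k-2$ times. The interaction of all pairs is $\lesssim TP^2\le P^{18}$, so the remainder is at most $m$. This proves \eqref{n1}.

For \eqref{n2}, let $w^*=P^{-\eps}\theta^{-2}h$. By \eqref{shell}, the pairs with $|v-v'|>w^*$ contribute
$$\lsl\theta Z+P^\eps\theta^3A\lesssim\theta Z+\theta^2A.$$
By \eqref{QYD}, \eqref{w1} and \eqref{w3}, the remaining pairs contribute
$$\lesssim\theta\,Z^{1/2}\big(w^*Z/h+A\big)^{1/2}\lesssim P^{-\eps/2}Z+P^{\eps/2}\theta^2A .$$
It remains to estimate $A=A_{j+1}(h)$ by \eqref{AB} and \eqref{n1}, and to note that $\theta^2(P^{-3}h)^{5/3}\sim P^{-9}h$.
\end{proof}

\subsection{Distant Velocities}
Define
$$\cU_j=\big\{(z,z'):|u-u'|>h_2/2,\ \max(u,u')\ge\ell_j-d\big\},\qquad Y_j=Y_e[\cU_j].$$
The quantity $Y_j$ is nondecreasing in $j$.

\begin{lemma}\label{far}
For $j<n$ we have
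$$Y_j\lesssim P^{-1}m+P^{-4}Z_{j+1}+P^{-3}W_{j+1}+P^{-1}Y_{j+1}.$$
\end{lemma}

\begin{proof}
First consider the pairs with $\min(u,u')\ge\ell_j-4d$. Let $\gamma$ be a cutoff on the scale $d$ that equals $1$ above $\ell_j-5d$ and vanishes below $\ell_j-6d$. Apply Lemma \ref{cross} with $\eta=\gamma(\xi)\gamma(\xi')\,\sigma((\xi-\xi')/d)$. By Lemma \ref{env}(1), $\eta\,(u-u')\gtrsim P$ on these pairs. By Lemma \ref{TV}, they contribute $\lesssim mP^{-2}Z_{j+1}\lesssim P^{-4}Z_{j+1}$.

By symmetry, it remains to treat $\cR=\{u\ge\ell_j-d,\ u'<\ell_j-4d\}$. Let $\psi$ be a cutoff on the scale $d$ that equals $1$ below $\ell_j-\frac72d$ and vanishes above $\ell_j-3d$. For $r>0$, consider
$$J(t)=\iint\sigma\Big(\frac{y-y'}r\Big)H(t,u)\,\psi(\xi')\,ff'.$$
Then $|J|\lesssim mP$. We have $u-u'\ge0.9d$ wherever $H(t,u)\psi(\xi')\ne0$, and $H(t,u)\psi(\xi')\gtrsim P$ on $\cR$. Hence the term of $J'$ in which $\sigma$ is differentiated is at least a multiple of $P^2/r$ times the mass of the pairs in $\cR$ with $|y-y'|\le r$.

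We estimate the time integrals of the other terms. The term containing $D_t\psi(\xi')$ is $\lesssim mZ_{j+1}$ by Lemma \ref{TV}. The term containing $\partial_tH$ is $\lesssim P^{-1}W_{j+1}$ by \eqref{Hest}. The last term is $\int S(y)a(\xi)E\cdot e\,f$, where
$$S(y)=\int\sigma\Big(\frac{y-y'}r\Big)\psi(\xi')f',\qquad|S|\lesssim1 .$$
After symmetrization, it is bounded by a constant times
$$\iint\frac{|a(\xi)-a(\xi'')|}{|x-x''|^2}ff''+\iint a(\xi)\frac{|S(y)-S(y'')|}{|x-x''|^2}ff''.$$
The first integral is again controlled by \eqref{Hest}. For the second, if $|x-x''|\le R$, then
$$|S(y)-S(y'')|\lesssim\frac R{2r+R}\int_{|y'-y|\le2r+R}\psi(\xi')f'.$$
The mass in $B(x,R)$ is $\lesssim\min(P^3R^3,1)$, and the sum of $R^{-1}\min(P^3R^3,1)$ over dyadic $R$ is $\lesssim P$. Every pair with $a(\xi)\psi(\xi')\ne0$ lies in $\cU_{j+1}$. The time integral of the second integral is therefore $\lesssim PY_{j+1}$.

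Integrating $J'$ and taking the supremum over $r$, we obtain
$$P^2\,Y_e[\cR]\lesssim mP+mZ_{j+1}+P^{-1}W_{j+1}+PY_{j+1}.$$
Since $m\lesssim P^{-2}$, the lemma follows.
\end{proof}

\section{Decay of the Tail and Proof of the Theorem}\label{final}
We now fix $n=2+(k+1)\lceil400/\eps\rceil$ and collect the estimates.

\begin{lemma}\label{tail}
Assume \eqref{A} and \eqref{B}. If $P$ is sufficiently large, then
$$\int_{u>c_*+\delta P}f(t)\le P^{-\eps}m\qquad\text{for }0\le t\le T.$$
\end{lemma}

\begin{proof}
Let $j+k+1\le n$. We split $\cS_j$ according to the size of $|u-u'|$. The scales $h$ below are of the form $2^{-i}h_2$, and there are $O(\log P)$ of them.

\emph{Small differences.} The pairs of $\cS_j$ with $|u-u'|\le h_0$ lie in $\cW_j(h_0)$. Those with $h<|u-u'|\le2h$, where $h_0\le h<h_1$, lie in $\cW_j^>(h)$. The weight $|u-u'|+h_1$ is at most $2h_1$ on all of these pairs. By Lemma \ref{near} and the inequality $h_1Z_{j+k+1}\le W_{j+k+1}$, their contribution to $W_j$ is
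\begin{equation}\label{small}
\lsl P^{-\eps/2}W_{j+k+1}+m+P^{3\eps}TmP^{-9}h_1^2\lesssim P^{-\eps/2}W_{j+k+1}+mP^{2-2\eps}.
\end{equation}
Here the last term of \eqref{n1} at $h=h_0$ is of lower order. The final inequality in \eqref{small} is the only place where the full strength of $T\le P^{16-7\eps}$ is used.

\emph{Intermediate differences.} Let $h_1\le h\le h_2/2$, and let $\cR$ be the set of pairs in $\cS_j$ with $h<|u-u'|\le2h$. Given such a pair and any $z''$, one of $u$ and $u'$ is at distance greater than $h/2$ from $u''$. Both lie within $2h$ of a thin level. The hypothesis of Lemma \ref{three} therefore holds with
$$\cR^*=\cU_j\cup\bigcup_{h/2\le h'\le h_2/2}\cW_j^>(h').$$
By \eqref{w1}, $Y[\cR^*]\lesssim Y_j+P^{-3}h^{-1}Z_{j+1}$. These pairs thus contribute to $W_j$ an amount
$$\lsl hP^{1/2}\big(Y[\cR^*]+P^{-200}\big)\lesssim P^{3/2}Y_j+P^{-5/2}Z_{j+1}+m .$$

\emph{Large differences.} Let $\cR$ be the set of pairs in $\cS_j$ with $|u-u'|>h_2$. Suppose that $u>u'$, so that $u\ge\ell_j$. If $u''<u-h_2/2$, then $(z,z'')\in\cU_j$. Otherwise $(z',z'')\in\cU_j$. Lemma \ref{three} applies with $\cR^*=\cU_j$, and these pairs contribute $\lsl P^{3/2}Y_j+m$.

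Now set $\Xi_j=W_j+P^{3/2}Y_j$. By Lemma \ref{far} and the bound $P^{-5/2}Z_{j+1}\lesssim P^{-\eps}W_{j+1}$,
$$P^{3/2}Y_j+P^{-5/2}Z_{j+1}\lesssim P^{-\eps}\,\Xi_{j+1}+mP^{1/2}.$$
Since $\Xi_j$ is nondecreasing in $j$, the three cases together give
$$\Xi_j\lsl P^{-\eps/2}\,\Xi_{j+k+1}+mP^{2-2\eps}.$$
The bounds $\rho\lesssim P^3$ and $|x|\lesssim P^{17}$ imply $\Xi_n\lesssim P^{60}$. Iterating $\lceil400/\eps\rceil$ times from $j=1$, and using $m\ge P^{-100}$, we find $W_1\le\Xi_1\lsl mP^{2-2\eps}$. By \eqref{mass} with $j=0$, the mass above $\ell_0=c_*+\delta P$ is $\lsl P^{-2\eps}m$. For large $P$ this is at most $P^{-\eps}m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose $\eps\in(0,\frac1{100}]$ so that $\beta(16-7\eps)\ge1$. Suppose that the maximal speed first reaches a large value $P$ at a time $T\le P^{16-7\eps}$. Then \eqref{A} holds, and we derive a contradiction.

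There are a characteristic $(X(t),V(t))$ in the support of $f$ and a vector $e\in\{\pm e_i\}$ with $V(T)\cdot e\ge P/2$. Let $t_0<T$ be the last time at which $V\cdot e=P/4$.

Apply Lemma \ref{tail} successively $\lceil100/\eps\rceil$ times, starting with $c_*=P/10$ and $m=C_0P^{-2}$. After each step, replace $c_*$ by $c_*+\delta P$ and $m$ by $\max(P^{-\eps}m,P^{-100})$. By the choice of $\delta$, we obtain
$$\int_{u>P/5}f(t)\le P^{-100}\qquad\text{for }0\le t\le T.$$
On $[t_0,T]$, every other particle satisfies $V(t)\cdot e-u\ge P/20$. Hence, for each $r>0$,
$$\frac d{dt}\int\sigma\Big(\frac{X(t)\cdot e-y}r\Big)f\ge\frac P{20r}\int_{|x-X(t)|\le r}\rho\,dx-\frac{CP^{-99}}r .$$
The differentiated quantity is bounded, so
$$\int_{t_0}^T\!\!\int_{|x-X(t)|\le r}\rho\,dx\,dt\lesssim\frac rP+P^{-84}.$$
Divide by $r$ and sum over dyadic $r$ between $P^{-10}$ and $CP^{17}$. At smaller distances, use $\rho\lesssim P^3$. This gives $\int_{t_0}^TU(t,X(t))\,dt\lsl P^{-1}$. By \eqref{ball},
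$$\frac P4\le\int_{t_0}^T|E(t,X(t))|\,dt\lsl P^{1/2}\int_{t_0}^TU(t,X(t))\,dt\lsl P^{-1/2}.$$
This is impossible once $P$ exceeds some $P_*=P_*(f_0,\eps)$.

Therefore the maximal speed reaches a value $P>P_*$ only after time $P^{16-7\eps}$. It follows that $P(t)\le\max\big(P_*,t^{1/(16-7\eps)}\big)$ for all $t\ge0$, and the proof is complete.
\end{proof}

\end{document}
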